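# Unbounded distributional solutions for the porous medium equation and non-uniqueness with measures as data

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is shown that the equation
$$u_t-\Delta(|u|^{m-1}u)=0,\qquad t\in(0,T),\ x\in\mathbb R^d,$$
where $d\ge1$, $m>0$ and $m\neq1$, has infinitely many distributional solutions in $C([0,T];L^r)$ for each initial datum in $L^1\cap L^\infty$. Here $\max(1,m)\le r<r_*$, for an explicit exponent $r_*>\max(1,m)$. If $m>1$, there is a nonzero solution with compact support in space and time, and it is not locally bounded. Hence the sign condition in the Dahlberg–Kenig regularity theorem and the boundedness condition in the Brezis–Crandall uniqueness theorem cannot be dropped. For $m>1$, any two bounded measures whose difference lies in $\Delta L^1$ are joined by a solution which follows the $L^1$ contraction semigroup outside a closed set of times of Hausdorff dimension zero.

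## 1. Introduction

This paper concerns the nonlinear diffusion equation
$$u_t-\Delta\beta(u)=0\ \text{ in }(0,T)\times\mathbb R^d,\qquad \beta(u)=|u|^{m-1}u,\tag{1.1}$$
where $d\ge1$, $m>0$ and $m\ne1$. It is the porous medium equation if $m>1$ and the fast diffusion equation if $m<1$. It is also the basic example of a nonlinear Fokker–Planck equation.

Equation (1.1) makes sense in distributions as soon as $u$ and $\beta(u)$ are locally integrable. This raises two questions, both of which have positive answers for the heat equation.

- **(Q1)** For $m>1$, is every distributional solution locally bounded?
- **(Q2)** Is a distributional solution in $C([0,T];L^1)$ determined by its initial datum?

Positive answers are known under additional assumptions. B. Dahlberg and C. Kenig [12] proved that, for $m>1$, every *nonnegative* distributional solution is locally Hölder continuous. H. Brezis and M. Crandall [7] proved uniqueness for *bounded* solutions whose difference is integrable. M. Pierre [21] allowed measures as initial data, for nonnegative solutions which are bounded for positive times. For $m<1$, M. Herrero and M. Pierre [16] proved uniqueness when $u_t\in L^1_{\rm loc}$. The classical $H^{-1}$ argument requires $|u|^{m+1}$ to be integrable. We refer to [13], [22] for this theory, and to [2], [19] for recent uniqueness and non-uniqueness results on Fokker–Planck equations and their stochastic counterparts.

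As far as we know, (Q1) and (Q2) have remained open without such assumptions. We show that both answers are negative, in every dimension and for every exponent in question.

Our treatment of measure data follows the method of V. Barbu and M. Röckner [3]. They build distributional solutions from the contraction semigroup in $L^1$. Its $L^1$–$L^\infty$ regularizing effect then keeps $\beta(u)$ integrable up to one exceptional time, at which $u$ is only a measure. Here the solutions are also made of semigroup trajectories, but the exceptional times form a Cantor-type set. The contraction property lets us replace an approximate solution by exact trajectories on most of the time axis. The regularizing effect, used in both time directions, lets us prescribe measures at both ends.

On the remaining time intervals the error is reduced by a staircase laminate. This device is due to D. Faraco [15] (see also [1]). The closest earlier work is that of M. Colombo and R. Tione [10], who used it to construct non-classical solutions of the elliptic $p$-Laplace equation. Our laminate is a parabolic counterpart of theirs. Concentrating an error in time by gluing exact solutions is an idea from fluid dynamics ([18], [8], [9]), and so is the control of oscillations on every time slice ([14]). Irregular solutions of parabolic problems were constructed earlier for non-monotone fluxes [17] and for systems [20]. Equation (1.1) is scalar and strictly monotone.

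The first main result is stated in Section 2 and proved in Section 3. Section 4 reduces the exceptional times to a set of dimension zero, and Section 5 treats measures as data. The elementary estimates for the laminate are in the Appendix.

**Notation.** We write $L^p=L^p(\mathbb R^d)$, with norm $|\cdot|_p$. For a function of $(t,x)$ we set $\|u\|_p=\sup_t|u(t)|_p$, where $t$ ranges over the interval under consideration. The symbol $\iint$ denotes the integral over the product of this interval and $\mathbb R^d$. An interval $J$ has interior $J^\circ$, set of endpoints $\partial J$ and length $|J|$. The open ball of radius $R$ about $0$ is $B_R$. The space $\mathcal M_b$ of bounded signed measures on $\mathbb R^d$ carries the topology $\sigma(\mathcal M_b,C_b)$. Constants $C$ depend only on $d,m,r$.

## 2. Distributional solutions to equation (1.1)

Let $S(t)$ be the semigroup of mild solutions to (1.1) in $L^1$, given by the Crandall–Liggett theorem [11]. We shall use the following classical facts (see [4]–[7], [22], and [3] for equations with drift).

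**(S1)** $S(t)$ is a strongly continuous semigroup of order preserving contractions on $L^1$, and $S(t)(-f)=-S(t)f$.

**(S2)** If $f\in L^1\cap L^\infty$, then $|S(t)f|_\infty\le|f|_\infty$ and
$$S(t)f-f=\Delta\int_0^t\beta(S(s)f)\,ds\quad\text{in }\mathcal D'(\mathbb R^d).$$

**(S3)** If $m>1$ and $\alpha=\frac d{2+(m-1)d}$, then, for $f\in L^1$ and $t,h>0$,
$$|S(t)f|_\infty\le Ct^{-\alpha}|f|_1^{2\alpha/d},\qquad |S(t+h)f-S(t)f|_1\le C\,\frac ht\,|f|_1 .$$

**(S4)** If $m>1$ and $f\in L^\infty$ vanishes for $|x|\ge R$, then $S(t)f$ vanishes for $|x|\ge R+C(|f|_\infty^{m-1}t)^{1/2}$.

**Definition 2.1.** Let $I$ be an interval. A continuous function $u:I\to L^1_{\rm loc}$ is a *distributional solution* to (1.1) if $\beta(u)\in L^1_{\rm loc}(I\times\mathbb R^d)$ and
$$u(t)-u(s)=\Delta\int_s^t\beta(u(\tau))\,d\tau\quad\text{in }\mathcal D'(\mathbb R^d),\ \ \forall s,t\in I.\tag{2.1}$$
A time $t_0\in I^\circ$ is *regular* if there are $t_1<t_0<t_2$ such that $u(t_1)\in L^1\cap L^\infty$ and $u(t)=S(t-t_1)u(t_1)$ on $[t_1,t_2]$. The other times in $I^\circ$ form the relatively closed set $\Sigma(u)$ of *singular times*.

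Identity (2.1) implies (1.1) in $\mathcal D'(I^\circ\times\mathbb R^d)$. Solutions on adjacent intervals can be concatenated if they agree at the common endpoint.

We set
$$r_*=\sup_{\sigma>0}\left(\frac1{1+\sigma}+\frac{m\sigma^m}{1+\sigma^m}\right).\tag{2.2}$$
Taking $\sigma$ large if $m>1$, and $\sigma$ small if $m<1$, we see that $r_*>\max(1,m)$. Moreover, $r_*<m+1$.

The first main result is the following.

**Theorem 2.2.** *Let $m\ne1$, $\max(1,m)\le r<r_*$ and $T>0$. For every $f\in L^1\cap L^\infty$ and $g\in C_0^\infty(\mathbb R^d)$ there is a distributional solution $u\in C([0,T];L^r)$ to (1.1) such that*
$$u(0)=f,\qquad u(T)=f+\Delta g,$$
*and $\Sigma(u)$ has Lebesgue measure zero. In particular, $f$ is the initial datum of infinitely many such solutions.*

*If $m>1$ and $f,g$ have compact support in $B_R$, then $u$ can be chosen to vanish for $|x|\ge R$.*

For $m<1$, the choice $r=1$ answers (Q2). For $m>1$, both questions are answered by the next statement.

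**Corollary 2.3.** *Let $1<m\le r<r_*$. Then (1.1) has a nonzero distributional solution $u\in C(\mathbb R;L^1\cap L^r)$ with compact support in $\mathbb R\times\mathbb R^d$. It does not belong to $L^{m+1}_{\rm loc}(\mathbb R\times\mathbb R^d)$, and so it is not locally bounded.*

**Proof.** Fix a nonzero $g\in C_0^\infty(\mathbb R^d)$. By Theorem 2.2 we can join $0$ to $\Delta g$, and then $\Delta g$ to $0$, by compactly supported solutions. We extend the result by zero.

The function $\psi(t)=\int_{-\infty}^t\beta(u)\,ds$ has compact support in $x$ and satisfies $\Delta\psi=u$. Hence it also vanishes for large $t$. Its space-time mollifications $\psi_\varepsilon$ therefore satisfy
$$\iint\Delta\psi_\varepsilon\,\partial_t\psi_\varepsilon=-\frac12\iint\partial_t|\nabla\psi_\varepsilon|^2=0.$$
If $u\in L^{m+1}$, then $\psi_t=\beta(u)\in L^{(m+1)/m}$. Letting $\varepsilon\to0$ gives $\iint|u|^{m+1}=0$, a contradiction. ∎

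**Remark 2.4.** One has $r_*>2.08$ for $m=2$, and $r_*-m\to\frac12$ as $m\to\infty$. We do not claim that $r_*$ is optimal. The range $r_*\le r<m+1$ is not decided here.

## 3. Proof of Theorem 2.2

The plan is to relax (1.1) to the linear equation $u_t=\Delta q$, and then to remove the defect $q-\beta(u)$ step by step.

Set $\gamma=r/m\ge1$. For $z=(a,b)\in\mathbb R^2$ let
$$e(z)=b-\beta(a),\qquad \Gamma=\{z\in\mathbb R^2:\ e(z)=0\}.$$
We note that
$$\beta:L^r\to L^\gamma\ \text{ is uniformly continuous on bounded sets.}\tag{3.1}$$
Indeed, $|\beta(u)-\beta(v)|_\gamma$ is at most $2|u-v|_r^m$ if $m<1$, and at most $m(|u|_r+|v|_r)^{m-1}|u-v|_r$ if $m>1$. The same bounds hold for space-time norms.

For a compact interval $I$, let $\mathcal X(I)$ be the set of pairs $z=(u,q)$ of bounded functions on $I\times\mathbb R^d$ such that $u\in C(I;L^1)$, $q\in C(I;L^\gamma)$ and
$$u(t)-u(s)=\Delta\int_s^tq\,d\tau,\qquad\forall s,t\in I.\tag{3.2}$$
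For such a pair, $u\in C(I;L^r)$ and $e(z)\in C(I;L^\gamma)$. We shall use two operations on these pairs.

The first operation restarts the semigroup along a fine partition. Let $z\in\mathcal X(I)$ and $\theta\in(0,1)$. Divide $I$ into $n$ intervals $[t_i,t_{i+1}]$ of length $h$, and call
$$J_i=[t_{i+1}-\theta h,\,t_{i+1}]$$
the *windows*. Set
$$w_i(t)=S(t-t_i)u(t_i),\qquad \varphi_i=\int_{t_i}^{t_{i+1}}(q-\beta(w_i))\,ds\in L^\gamma\cap L^\infty.$$
By (3.2) and (S2),
$$\Delta\varphi_i=u(t_{i+1})-w_i(t_{i+1})\in L^1\cap L^\infty.\tag{3.3}$$
Choose smooth functions $\chi_i(t)$ equal to $0$ to the left of $J_i$ and to $1$ to the right of $J_i$, with $0\le\chi_i'\le2/(\theta h)$. Define $\tilde z=(\tilde u,\tilde q)$ on the $i$-th interval by
$$\tilde u=w_i+\chi_i\Delta\varphi_i,\qquad \tilde q=\beta(w_i)+\chi_i'\varphi_i.\tag{3.4}$$

Then $\tilde u(t_i)=u(t_i)$ for all $i$, $\tilde u\in C(I;L^1)$, and $\tilde z$ satisfies (3.2). The restriction of $\tilde z$ to $J_i$ lies in $\mathcal X(J_i)$. Between the windows, $\tilde u$ is a bounded semigroup trajectory and $e(\tilde z)=0$.

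**Lemma 3.1.** *Let $\varepsilon>0$. If $n$ is large enough, then, for every $\theta\in(0,1)$,*
$$\|\tilde u-u\|_1+\|\tilde u-u\|_r\le\varepsilon,\tag{3.5}$$
$$|e(\tilde z)(t)|_\gamma\le\varepsilon+\chi_i'(t)\int_{t_i}^{t_{i+1}}\big(|e(z)(s)|_\gamma+\varepsilon\big)\,ds,\qquad\forall t\in J_i.\tag{3.6}$$
*In particular, $|e(\tilde z)(t)|_\gamma\le\varepsilon$ for $t\in\partial J_i$.*

**Proof.** The set $\{u(t):t\in I\}$ is compact in $L^1$, and the maps $S(s)$ are contractions. Hence $S(s)u(t)\to u(t)$ in $L^1$ as $s\to0$, uniformly in $t$. It follows that
$$\max_i\ \sup_{t\in[t_i,t_{i+1}]}|w_i(t)-u(t)|_1\to0\quad\text{as }n\to\infty.$$
By (S2) the functions $w_i$ are uniformly bounded, so the same convergence holds in $L^r$. Together with (3.3) and (3.4), this gives (3.5).

By (3.1), both $\beta(w_i)-\beta(u)$ and $\beta(w_i)-\beta(\tilde u)$ tend to zero in $L^\gamma$, uniformly in $i$, $t$ and $\theta$. Since
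$$e(\tilde z)=\beta(w_i)-\beta(\tilde u)+\chi_i'\int_{t_i}^{t_{i+1}}\big(e(z)+\beta(u)-\beta(w_i)\big)\,ds,$$
we obtain (3.6). ∎

The second operation acts inside a window $J$. For $\psi\in C_0^\infty(J^\circ\times\mathbb R^d)$ put
$$L\psi=(\Delta\psi,\psi_t).$$
If $z\in\mathcal X(J)$, then $z+L\psi\in\mathcal X(J)$, and the two pairs agree near $\partial J$.

**Lemma 3.2.** *For every $\eta>0$ there is a constant $C_\eta$, depending only on $m,r,\eta$, with the following property. Given $z=(u,q)\in\mathcal X(J)$ and $\varepsilon>0$, there is $\psi\in C_0^\infty(J^\circ\times\mathbb R^d)$ such that*
$$\|e(z+L\psi)\|_\gamma\le\varepsilon+\max_{t\in\partial J}|e(z)(t)|_\gamma,\tag{3.7}$$
$$\|\Delta\psi\|_r^r\le\varepsilon+\eta\|u\|_r^r+C_\eta\|e(z)\|_\gamma^\gamma.\tag{3.8}$$
*If $z$ vanishes for $|x|\ge R$ and $R'>R$, then $\psi$ can be chosen to vanish for $|x|\ge R'$.*

To prove this we need to know which oscillations $L\psi$ can produce. The horizontal and vertical projections onto $\Gamma$ are
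$$\pi_1(a,b)=(\beta^{-1}(b),b),\qquad \pi_2(a,b)=(a,\beta(a)).$$
For $i=1,2$, $\kappa>0$ and $F\in C(\mathbb R^2)$, define
$$(P_{i,\kappa}F)(z)=\frac\kappa{1+\kappa}\,F(\pi_iz)+\frac1{1+\kappa}\,F\big(z+\kappa(z-\pi_iz)\big).\tag{3.9}$$
This is the transition operator of a random step with mean zero, which either projects $z$ onto $\Gamma$ or moves it in the opposite direction. Points of $\Gamma$ do not move. If $F$ also depends on $(t,x)$, these variables are treated as parameters.

**Lemma 3.3.** *Let $B$ be an open ball and $G=J^\circ\times B$. Let $z:\overline G\to\mathbb R^2$ be continuous, with values in $\Gamma$ outside a compact subset of $G$. Let $\mathcal P$ be a finite product of operators (3.9), let $\mathcal F\subset C(\overline G\times\mathbb R^2)$ be finite, and let $\varepsilon>0$. Then there is $\psi\in C_0^\infty(G)$ such that*
$$\left|\int_B\big(F(t,x,z+L\psi)-(\mathcal PF)(t,x,z)\big)\,dx\right|\le\varepsilon,\qquad\forall t\in J,\ F\in\mathcal F.\tag{3.10}$$

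**Proof.** Assume first that $\mathcal P=P_{i,\kappa}$. Then $z-\pi_iz=A(t,x)\mathbf e_i$, where $\mathbf e_1,\mathbf e_2$ is the standard basis of $\mathbb R^2$ and $A$ is continuous with compact support in $G$. Let $k$ be the $1$-periodic function equal to $\kappa$ on $[0,\frac1{1+\kappa})$ and to $-1$ on $[\frac1{1+\kappa},1)$. It has mean zero, and
$$(\mathcal PF)(t,x,z)=\int_0^1F\big(t,x,z+A(t,x)k(y)\mathbf e_i\big)\,dy.$$
Replace $A$ and $k$ by mollifications $\tilde A\in C_0^\infty(G)$ and $\tilde k$. This changes the right-hand side by an arbitrarily small amount, uniformly on $\overline G$. Since $\tilde k$ has mean zero, $\tilde k=K''$ for a smooth periodic function $K$.

For large $\omega$ set
$$\psi_\omega=\begin{cases}\omega^{-2}\tilde A\,K(y_\omega),\quad y_\omega=\omega x_1,&\text{if }i=1,\\[1mm] \omega^{-3}\tilde A\,K'(y_\omega),\quad y_\omega=\omega^3t+\omega x_1,&\text{if }i=2.\end{cases}$$
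In both cases, differentiation gives
$$L\psi_\omega=\tilde A\,\tilde k(y_\omega)\,\mathbf e_i+O(\omega^{-1})\quad\text{uniformly on }\overline G.$$
The function $\Phi(t,x,y)=F(t,x,z+\tilde A\tilde k(y)\mathbf e_i)-F(t,x,z)$ is uniformly continuous, periodic in $y$ and compactly supported in $(t,x)$. Therefore
$$\int_B\Phi(t,x,c+\omega x_1)\,dx\to\int_B\int_0^1\Phi(t,x,y)\,dy\,dx\quad\text{as }\omega\to\infty,$$
uniformly in $t\in J$ and $c\in\mathbb R$. This proves (3.10) for one factor.

Now let $\mathcal P=P_{i,\kappa}\mathcal P'$. Apply the first part to the continuous functions $\mathcal P'F$, with $\varepsilon/2$, to obtain $\psi'$. The field $z+L\psi'$ again takes values in $\Gamma$ outside a compact subset of $G$. By induction on the number of factors, the lemma applies to this field and to $\mathcal P'$, with $\varepsilon/2$, and gives $\psi''$. Then $\psi=\psi'+\psi''$ satisfies (3.10). ∎

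**Proof of Lemma 3.2.** Let $0<\delta<\min(1,\varepsilon)$. We truncate and mollify $u$ and $e(z)$ in $x$, and we also cut off $e(z)$ in a small neighbourhood of $\partial J$. This gives continuous, compactly supported functions $\hat u,\hat e$ on $J\times\mathbb R^d$, with $\hat e=0$ near $\partial J$, such that
$$\|\hat u\|_r\le\|u\|_r,\qquad\|\hat u-u\|_r\le\delta,$$
$$\|\hat e\|_\gamma\le\|e(z)\|_\gamma,\qquad\|\hat e-e(z)\|_\gamma\le\delta+\max_{t\in\partial J}|e(z)(t)|_\gamma.$$
Let $B$ be an open ball containing their spatial supports. In the situation of the last assertion of the lemma, we can take $B=B_{R'}$. Put $\hat z=(\hat u,\beta(\hat u)+\hat e)$.

Let $P$ be the operator of Lemma A.1 in the Appendix. We apply Lemma 3.3 to $\hat z$, with $\mathcal P=P^j$ and the two functions
$$F_1(t,x,\zeta)=|e(\zeta)|^\gamma,\qquad F_2(t,x,\zeta)=|\zeta_1-\hat u(t,x)|^r.$$
If $j$ is large, then (A.2) and (A.3) yield $\psi\in C_0^\infty(J^\circ\times B)$ with
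$$\|e(\hat z+L\psi)\|_\gamma\le\delta,\qquad \|\Delta\psi\|_r^r\le\delta+\eta\|\hat u\|_r^r+C_\eta\|\hat e\|_\gamma^\gamma.$$
This proves (3.8), and it bounds $\|\Delta\psi\|_r$ independently of $\delta$. Moreover,
$$\begin{aligned}e(z+L\psi)={}&e(\hat z+L\psi)+\big(e(z)-\hat e\big)\\&+\big(\beta(u)-\beta(\hat u)\big)-\big(\beta(u+\Delta\psi)-\beta(\hat u+\Delta\psi)\big).\end{aligned}\tag{3.11}$$
By (3.1), the last two terms tend to zero in $\|\cdot\|_\gamma$ as $\delta\to0$. Hence (3.7) holds for small $\delta$. ∎

**Proof of Theorem 2.2 (continued).** Let $I=[0,T]$. We construct bounded pairs $z_k=(u_k,q_k)$ and finite families $\mathcal J_k$ of disjoint compact intervals, with unions $E_0\supset E_1\supset\cdots$, such that:

- **(a)** $u_k\in C(I;L^1)$, $z_k$ satisfies (3.2) on $I$, and $z_k\in\mathcal X(J)$ for each $J\in\mathcal J_k$.
- **(b)** $e(z_k)=0$ outside $E_k$, and all but finitely many times outside $E_k$ are regular for $u_k$.
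- **(c)** $u_{k+1}=u_k$ outside $E_k$ and on $\partial I$.

We start with
$$\mathcal J_0=\{I\},\qquad z_0=\Big(f+\frac tT\,\Delta g,\ \frac gT\Big).$$
To pass from $k$ to $k+1$, apply (3.4) on each interval of $\mathcal J_k$ and call the result $\tilde z$. Let $\mathcal J_{k+1}$ be the family of all the windows. Then add a perturbation $L\psi$ in each window. Properties (a)–(c) hold for any choice of the parameters, which we now specify.

Put $\eta_k=2^{-(k+2)r}$, and fix positive numbers $\delta_k\to0$ such that $C_{\eta_k}(5\delta_k)^\gamma\le\eta_k$. At step $k$ we use Lemma 3.1 with $\theta=\frac12$ and Lemma 3.2 with $\eta=\eta_k$. In both we take a small tolerance $\varepsilon\le\delta_{k+1}/2$. By (3.7) and the last assertion of Lemma 3.1,
$$\|e(z_{k+1})\|_\gamma\le\delta_{k+1},\qquad k\ge0.\tag{3.12}$$
For $k\ge1$ and $\varepsilon$ small, (3.6) and (3.12) give
$$\|e(\tilde z)\|_\gamma\le\varepsilon+4(\delta_k+\varepsilon)\le5\delta_k.$$
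Hence, by (3.5) and (3.8), after decreasing $\varepsilon$ if necessary,
$$\|u_{k+1}-u_k\|_r\le\varepsilon+\varepsilon^{1/r}+2^{-k-2}\big(\|u_k\|_r+\varepsilon+1\big)\le2^{-k}\big(1+\|u_k\|_r\big).$$

Since $\prod_k(1+2^{-k})<\infty$, the norms $\|u_k\|_r$ are bounded. Therefore $u_k$ converges in $C(I;L^r)$ to some $u$. By (3.1) and (3.12), $q_k\to\beta(u)$ in $L^\infty(I;L^\gamma)$. Passing to the limit in (3.2), we obtain (2.1).

By (c), $u$ has the required values at $0$ and $T$, and $u=u_k$ outside $E_k$. So (b) implies
$$\Sigma(u)\subset\Big(\bigcap_kE_k\Big)\cup\{\text{a countable set}\}.\tag{3.13}$$
The set $E_k$ has measure $2^{-k}T$, so $\Sigma(u)$ is a null set.

Finally, let $m>1$ and suppose that $z_k$ vanishes for $|x|\ge R_k$, where $R_k<R$. Fix $R_{k+1}\in(R_k,R)$. By (S4), the operation (3.4) enlarges the support arbitrarily little when $n$ is large. By Lemma 3.2, the same is true of the perturbation. Thus we may arrange that $z_{k+1}$ vanishes for $|x|\ge R_{k+1}$, and the last assertion follows by induction. ∎

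## 4. Singular times of dimension zero

In this section $m>1$ and $r=m$, so that $\gamma=1$. The time integral of the bound (3.6) does not grow as $\theta\to0$. We can therefore make the windows arbitrarily short.

**Theorem 4.1.** *Let $m>1$, $(v,q)\in\mathcal X(I)$ and $\varepsilon>0$. Then there is a distributional solution $u\in C(I;L^1)$ to (1.1) such that $u=v$ on $\partial I$, the set $\Sigma(u)$ has Hausdorff dimension zero, and*
$$\|u-v\|_1\le\varepsilon,\qquad\iint|u|^m\le C\varepsilon+C\iint\big(|v|^m+|q|\big).\tag{4.1}$$

**Proof.** We begin with a variant of Lemma 3.2.

**Lemma 4.2.** *Given $z=(u,q)\in\mathcal X(J)$ and $\varepsilon>0$, there is $\psi\in C_0^\infty(J^\circ\times\mathbb R^d)$ such that*
$$\|\Delta\psi\|_1\le\varepsilon,\qquad\iint|e(z+L\psi)|\le\varepsilon,\qquad\iint|\Delta\psi|^m\le\varepsilon+C\iint\big(|u|^m+|e(z)|\big).$$

**Proof.** Choose $\hat u,\hat e,\hat z$ as in the proof of Lemma 3.2. We may require in addition that $\iint|\hat e-e(z)|\le\delta$. Let $P$, $N$ and $\tau$ be as in Lemma A.1, and take
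$$\mathcal P=P_{2,H}P^j,\qquad H>0.$$

Consider the corresponding random walk started at $\zeta=(a,b)$, and let $(U,Q)$ be its final position. With probability $\frac H{1+H}$ it moves to $(a,\beta(a))$ and stays there. With probability $\frac1{1+H}$ it first moves to $\zeta'=(a,b+He(\zeta))$, and
$$N(\zeta')^m\le C(1+H)N(\zeta)^m.$$
Applying (A.1) and (A.2) at $\zeta'$, we get
$$\mathbb E|U-a|^s\le C(1+H)^{\frac sm-1}N(\zeta)^s\quad(s=1,m),\qquad \mathbb E|e(U,Q)|\le C\tau^jN(\zeta)^m.$$

Now apply Lemma 3.3 to $\hat z$ and the three functions $|\zeta_1-\hat u|$, $|\zeta_1-\hat u|^m$ and $|e(\zeta)|$. Since $m>1$, for large $H$ and $j$ we obtain $\psi$ with
$$\|\Delta\psi\|_1\le\delta,\qquad\iint|e(\hat z+L\psi)|\le\delta,\qquad\iint|\Delta\psi|^m\le\delta+C\iint\big(|\hat u|^m+|\hat e|\big).$$
The last bound is uniform as $\delta\to0$. The lemma therefore follows, for small $\delta$, from (3.11) and the space-time form of (3.1). ∎

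**Proof of Theorem 4.1 (continued).** Put $\varepsilon_k=2^{-k-1}\varepsilon$. We construct $z_k$ and $\mathcal J_k$ with properties (a)–(c) of Section 3 and with
$$\iint|e(z_k)|\le\varepsilon_k.\tag{4.2}$$
Let $\mathcal J_0=\{I\}$, and obtain $z_0$ from $(v,q)$ by Lemma 4.2 with tolerance $\varepsilon_0$.

Given $z_k$, apply Lemma 3.1 on each interval of $\mathcal J_k$. Since $\int\chi_i'\,dt=1$, we can choose the partitions so fine that, for every $\theta$,
$$\|\tilde u-u_k\|_1\le\frac{\varepsilon_{k+1}}2,\qquad\iint|\tilde u-u_k|^m\le\varepsilon_k,\qquad\iint|e(\tilde z)|\le2\varepsilon_k.$$
This fixes the number of windows. By (3.5), $\|\tilde u\|_m$ is bounded independently of $\theta$. Hence we can choose $\theta$ so small that
$$\int_{E_{k+1}}|\tilde u(t)|_m^m\,dt\le\varepsilon_k,\qquad\sum_{J\in\mathcal J_{k+1}}|J|^{\frac1{k+1}}\le2^{-k}.\tag{4.3}$$
Next apply Lemma 4.2 in each window, with tolerances whose sum is at most $\varepsilon_{k+1}/2$. The resulting pair $z_{k+1}$ satisfies (4.2) with $k+1$ in place of $k$, and
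$$\|u_{k+1}-u_k\|_1\le\varepsilon_{k+1},\qquad\iint|u_{k+1}-u_k|^m\le C\varepsilon_k.$$

Thus $u_k\to u$ in $C(I;L^1)$ and in $L^m(I\times\mathbb R^d)$, and (4.1) holds. By (4.2), $q_k\to\beta(u)$ in $L^1(I\times\mathbb R^d)$, so $u$ satisfies (2.1).

By (4.3), $\sum_{J\in\mathcal J_k}|J|^s\to0$ for every $s>0$. Hence $\bigcap_kE_k$ has Hausdorff dimension zero, and by (3.13) so does $\Sigma(u)$. ∎

**Corollary 4.3.** *Let $m>1$, and let $v\in C([0,T];L^1)$ be such that $\int v(t,x)\,dx$ does not depend on $t$. Then $v$ is a limit in $C([0,T];L^1)$ of distributional solutions which lie in $L^m((0,T)\times\mathbb R^d)$ and whose singular times have dimension zero.*

**Proof.** Bounded harmonic functions are constant. By the Hahn–Banach theorem, $\Delta C_0^\infty(\mathbb R^d)$ is therefore dense in the set of functions in $L^1$ with integral zero. It follows that $v$ is a uniform limit of piecewise affine curves with vertices $f+\Delta g_i$, where $f\in L^1\cap L^\infty$ and $g_i\in C_0^\infty(\mathbb R^d)$. Each affine piece is the first component of a pair in $\mathcal X$. Apply Theorem 4.1 to each piece and concatenate. ∎

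**Remark 4.4.** In Theorem 4.1, "dimension zero" cannot be replaced by "countable". Indeed, let $u\in C([0,T];L^1)$ be a solution with $\Sigma(u)$ countable. The continuous function $t\mapsto|u(t)-S(t)u(0)|_1$ is nonincreasing near every regular time, by (S1). Its upper right Dini derivative is thus nonpositive outside a countable set. Hence the function is nonincreasing, and $u(t)=S(t)u(0)$.

## 5. Equation (1.1) with measures as initial and final data

We now determine which pairs of measures can be joined by a solution.

**Theorem 5.1.** *Let $m>1$, $T>0$ and $\mu_0,\mu_1\in\mathcal M_b$. The following are equivalent.*

*(i) $\mu_1-\mu_0=\Delta g$ for some $g\in L^1$.*

*(ii) There is a distributional solution $u\in C((0,T);L^1)\cap L^m((0,T)\times\mathbb R^d)$ to (1.1) with $\|u\|_1<\infty$ and*
$$\lim_{t\to0}u(t)=\mu_0,\qquad\lim_{t\to T}u(t)=\mu_1\quad\text{in }\sigma(\mathcal M_b,C_b).$$

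*In this case there are infinitely many such solutions for which $\Sigma(u)$ has Hausdorff dimension zero. In particular, every $\mu_0\in\mathcal M_b$ is the initial datum of infinitely many solutions.*

**Proof.** If (ii) holds, we let $s\to0$ and $t\to T$ in (2.1) and get (i) with $g=\int_0^T\beta(u)\,dt$.

For the converse we need a semigroup trajectory issued from a measure. The next lemma is a known existence result. Its proof follows the scheme of [3, Section 5], and we include it to cover all $d\ge1$ and $m>1$.

**Lem 5.2.** *For every $\mu\in\mathcal M_b$ there is $v\in C((0,\infty);L^1)$ such that $\|v\|_1\le|\mu|(\mathbb R^d)$, $v(t)\to\mu$ as $t\to0$, and, for all $s,t>0$,*
$$v(t+s)=S(t)v(s),\qquad |v(t)|_\infty\le C_\mu t^{-\alpha},\qquad|\beta(v(t))|_1\le C_\mu t^{-\alpha(m-1)},\tag{5.1}$$
$$v(t)-\mu=\Delta\int_0^t\beta(v)\,ds.\tag{5.2}$$

**Proof.** Let $\rho_\varepsilon$, $0<\varepsilon\le1$, be standard mollifiers, and set
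$$v_\varepsilon(t)=S(t)(\mu*\rho_\varepsilon),\qquad w_\varepsilon(t)=S(t)(|\mu|*\rho_\varepsilon).$$
By (S1), $|v_\varepsilon|\le w_\varepsilon$ and $\|w_\varepsilon\|_1\le|\mu|(\mathbb R^d)$. By (S3), both families satisfy the bounds in (5.1) uniformly in $\varepsilon$. Note that $\alpha(m-1)<1$.

Test (S2) for $w_\varepsilon$ with $\xi(x/R)$, where $0\le\xi\le1$ is smooth, vanishes on $B_1$ and equals $1$ outside $B_2$. This gives
$$\int_{|x|\ge2R}|v_\varepsilon(t)|\,dx\le|\mu|(\{|x|\ge R-1\})+C_\mu R^{-2}t^{1-\alpha(m-1)}.\tag{5.3}$$

By (S2) and the second estimate in (S3), $\Delta\beta(v_\varepsilon(t))$ is a measure of total variation at most $C_\mu/t$. So, for fixed $t>0$, the functions $\beta(v_\varepsilon(t))$ are bounded in $W^{1,1}(\mathbb R^d)$, and a subsequence converges almost everywhere. By the $L^\infty$ bound and (5.3), the family $v_\varepsilon(t)$ is relatively compact in $L^1$.

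Choose a sequence $\varepsilon\to0$ along which $v_\varepsilon(1/j)$ converges for every $j$. By (S1), $v_\varepsilon(t)\to v(t)$ in $L^1$ for all $t>0$, and (5.1) holds. Identity (5.2) follows by dominated convergence. Finally, (5.2), (5.3) and the $L^1$ bound imply that $v(t)\to\mu$ in $\sigma(\mathcal M_b,C_b)$. ∎

**Proof of Theorem 5.1 (continued).** Assume (i), and let $v_0,v_1$ be given by Lemma 5.2 for $\mu_0,\mu_1$. By (5.2),
$$v_1(T/3)-v_0(T/3)=\Delta g_1,\qquad g_1=g+\int_0^{T/3}\big(\beta(v_1)-\beta(v_0)\big)\,ds\in L^1.$$
Since $\Delta g_1\in L^\infty$, the interior estimate for the Laplacian on unit balls shows that $g_1\in L^\infty$.

Fix any $\phi\in C_0^\infty(\mathbb R^d)$. We define $u$ in three parts.

On $(0,T/3]$, set $u=v_0$.

On $[T/3,2T/3]$, consider the piecewise affine curve which takes the values
$$v_0(T/3),\qquad v_0(T/3)+\Delta\phi,\qquad v_1(T/3)$$
at the times $T/3$, $T/2$ and $2T/3$. With $q=6\phi/T$ on the first piece and $q=6(g_1-\phi)/T$ on the second, both pieces belong to $\mathcal X$. Theorem 4.1 replaces them by solutions with the same endpoint values.

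On $[2T/3,T)$, consider the time-reversed pair
$$v(t)=v_1(T-t),\qquad q(t)=-\beta(v_1(T-t)).$$
It satisfies (3.2). Divide $[2T/3,T)$ into consecutive compact intervals $I_j$, $j\ge1$, which accumulate only at $T$. By (5.1), $(v,q)\in\mathcal X(I_j)$ for every $j$. Define $u$ on $I_j$ by Theorem 4.1 with $\varepsilon=2^{-j}$. Then (4.1) and (5.1) give
$$\int_{2T/3}^T|u(t)|_m^m\,dt\le C+C_{\mu_1}\int_0^{T/3}s^{-\alpha(m-1)}\,ds<\infty.$$
Also $|u(t)-v(t)|_1\to0$ as $t\to T$, and hence $u(t)\to\mu_1$.

The concatenation satisfies (ii). Its singular set is contained in a countable union of sets of dimension zero. Different choices of $\phi$ give different values of $u(T/2)$. ∎

**Remark 5.3.** By (5.2) and Theorem 5.1, a distributional solution can start from a Barenblatt profile and concentrate into a Dirac mass in finite time.

**Remark 5.4.** For $m>2$ and $d\ge3$, equation (1.1) satisfies the hypotheses of [3] with zero drift. So the class of signed distributional solutions in [3, Definition 5.1] is not a uniqueness class. Our results say nothing against uniqueness for nonnegative solutions, or for the associated McKean–Vlasov equations.

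## Appendix

**Lemma A.1.** *Let $\max(1,m)\le r<r_*$ and $\gamma=r/m$. There are $\sigma,\kappa_1,\kappa_2>0$ and $\tau\in(0,1)$, depending only on $m$ and $r$, with the following properties. Put*
$$P=P_{1,\kappa_1}P_{2,\kappa_2},\qquad N(a,b)=\max\big(|a|,\ \sigma^{-1}|b|^{1/m}\big),$$
*and let $Z_j=(U_j,Q_j)$ be the Markov chain with transition operator $P$ started at $z=(a,b)$. Then, for all $j\ge0$ and $\eta>0$,*
$$\mathbb E\,N(Z_j)^s\le CN(z)^s,\qquad1\le s\le r,\tag{A.1}$$
$$\mathbb E\,|e(Z_j)|^\gamma\le C\tau^jN(z)^r,\tag{A.2}$$
$$\mathbb E\,|U_j-a|^r\le\eta|a|^r+C_\eta|e(z)|^\gamma.\tag{A.3}$$

**Proof.** Choose $\sigma$ such that the expression in (2.2) exceeds $r$. For $\lambda>1$ set
$$\kappa_1=\frac{\lambda-1}{1+\sigma},\qquad\kappa_2=\frac{(\lambda^m-1)\sigma^m}{\sigma^m+\lambda^m},\qquad p=\frac1{(1+\kappa_1)(1+\kappa_2)}.$$
As $\lambda\to1$,
$$\log(p\lambda^r)=(\lambda-1)\left(r-\frac1{1+\sigma}-\frac{m\sigma^m}{1+\sigma^m}\right)+o(\lambda-1).$$
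We may therefore fix $\lambda>1$ such that $\tau:=p\lambda^r<1$.

Each round of the chain consists of a horizontal step followed by a vertical one. With probability $p$, neither step is a projection. In that case $(a,b)$ moves to $(a',b')$, where
$$a'=(1+\kappa_1)a-\kappa_1\beta^{-1}(b),\qquad b'=(1+\kappa_2)b-\kappa_2\beta(a').$$
Writing $N=N(a,b)$, we find
$$|a'|\le(1+\kappa_1+\kappa_1\sigma)N=\lambda N,$$
$$|b'|\le\big((1+\kappa_2)\sigma^m+\kappa_2\lambda^m\big)N^m=(\lambda\sigma N)^m.$$
Hence $N(a',b')\le\lambda N(a,b)$. If a projection does occur, the chain lands at a point of $\Gamma$ where $N$ is at most $CN(a,b)$, and it stays there.

Consequently, no projection occurs in the first $j$ rounds with probability $p^j$, and then $N(Z_j)\le\lambda^jN(z)$. For $i<j$, the first projection occurs in round $i+1$ with probability at most $p^i$, and then $Z_j\in\Gamma$ and $N(Z_j)\le C\lambda^iN(z)$. Since $p^i\lambda^{is}\le\tau^i$, summation gives (A.1). Since $|e|^\gamma\le CN^r$ and $e=0$ on $\Gamma$, we also get (A.2).

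It remains to prove (A.3). The chain commutes with the scaling $(a,b)\mapsto(\ell a,\ell^mb)$, $\ell>0$, so we first assume $N(z)=1$. For $j\ge j_0$, the outcomes with no projection in the first $j_0$ rounds contribute at most $C\tau^{j_0}$ to $\mathbb E|U_j-a|^r$. Fix $j_0$ so that this is at most $\eta/2$.

In all other outcomes, and whenever $j<j_0$, the point $Z_j$ is given by one of finitely many continuous functions of $z$. This list does not depend on $j$, and each function in it equals $z$ when $z\in\Gamma$. Since $\{N=1\}$ is compact, there is $\delta>0$ such that
$$\sup_j\mathbb E|U_j-a|^r\le\eta\qquad\text{if }N(z)=1,\ |e(z)|\le\delta.$$
If $|e(z)|>\delta$, we use (A.1) instead. After scaling, we obtain for every $z$
$$\mathbb E|U_j-a|^r\le\eta N(z)^r+C\delta^{-\gamma}|e(z)|^\gamma.$$
Since $N(z)^r\le C(|a|^r+|e(z)|^\gamma)$, this gives (A.3) after renaming $\eta$. ∎

## References

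[1] K. Astala, D. Faraco, L. Székelyhidi Jr., Convex integration and the $L^p$ theory of elliptic equations, *Ann. Sc. Norm. Super. Pisa* 7 (2008).

[2] V. Barbu, Y. Li, M. Röckner, Uniqueness for nonlinear Fokker–Planck equations with general diffusion terms and their associated nonlinear Markov processes, arXiv:2607.15903.

[3] V. Barbu, M. Röckner, Solutions for nonlinear Fokker–Planck equations with measures as initial data and McKean–Vlasov equations, *J. Funct. Anal.* 280 (2021), 108926.

[4] Ph. Bénilan, H. Brezis, M. G. Crandall, A semilinear equation in $L^1(\mathbb R^N)$, *Ann. Sc. Norm. Super. Pisa* 2 (1975).

[5] Ph. Bénilan, M. G. Crandall, The continuous dependence on $\varphi$ of solutions of $u_t-\Delta\varphi(u)=0$, *Indiana Univ. Math. J.* 30 (1981).

[6] Ph. Bénilan, M. G. Crandall, Regularizing effects of homogeneous evolution equations, in: *Contributions to Analysis and Geometry*, Johns Hopkins Univ. Press, 1981.

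[7] H. Brezis, M. G. Crandall, Uniqueness of solutions of the initial-value problem for $u_t-\Delta\varphi(u)=0$, *J. Math. Pures Appl.* 58 (1979).

[8] T. Buckmaster, M. Colombo, V. Vicol, Wild solutions of the Navier–Stokes equations whose singular sets in time have Hausdorff dimension strictly less than 1, *J. Eur. Math. Soc.* 24 (2022).

[9] A. Cheskidov, X. Luo, Sharp nonuniqueness for the Navier–Stokes equations, *Invent. Math.* 229 (2022).

[10] M. Colombo, R. Tione, Non-classical solutions of the $p$-Laplace equation, arXiv:2201.07484.

[11] M. G. Crandall, T. M. Liggett, Generation of semi-groups of nonlinear transformations on general Banach spaces, *Amer. J. Math.* 93 (1971).

[12] B. E. J. Dahlberg, C. E. Kenig, Weak solutions of the porous medium equation, *Trans. Amer. Math. Soc.* 336 (1993).

[13] P. Daskalopoulos, C. E. Kenig, *Degenerate Diffusions*, European Mathematical Society, 2007.

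[14] C. De Lellis, L. Székelyhidi Jr., On admissibility criteria for weak solutions of the Euler equations, *Arch. Ration. Mech. Anal.* 195 (2010).

[15] D. Faraco, Milton's conjecture on the regularity of solutions to isotropic equations, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 20 (2003).

[16] M. A. Herrero, M. Pierre, The Cauchy problem for $u_t=\Delta u^m$ when $0<m<1$, *Trans. Amer. Math. Soc.* 291 (1985).

[17] K. Höllig, Existence of infinitely many solutions for a forward backward heat equation, *Trans. Amer. Math. Soc.* 278 (1983).

[18] P. Isett, A proof of Onsager's conjecture, *Ann. of Math.* 188 (2018).

[19] H. Lü, Non-uniqueness for nonlinear Fokker–Planck equations and their associated distribution-dependent SDEs, arXiv:2606.31500.

[20] S. Müller, M. O. Rieger, V. Šverák, Parabolic systems with nowhere smooth solutions, *Arch. Ration. Mech. Anal.* 177 (2005).

[21] M. Pierre, Uniqueness of the solutions of $u_t-\Delta\varphi(u)=0$ with initial datum a measure, *Nonlinear Anal.* 6 (1982), 175–187.

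[22] J. L. Vázquez, *The Porous Medium Equation: Mathematical Theory*, Oxford Univ. Press, 2007.
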